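\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A polynomial improvement for the Ramsey number $r(C_4,t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $r(C_4,t) \ge t^{11/7-o(1)}$ as $t \to \infty$. The best previous exponent was $3/2$. It was obtained by Spencer in 1977, and it is also the exponent given by the $C_4$-free process and by random subsets of polarity graphs.

Our graphs are triangle-free as well, so there are $n$-vertex graphs of girth at least five and chromatic number at least $n^{4/11-o(1)}$, whereas random graphs give $n^{1/3-o(1)}$.
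\end{abstract}

\section{Introduction}

For a graph $F$, let $r(F,t)$ be the least $n$ such that each $n$-vertex graph contains a copy of $F$ or an independent set of size $t$. For decades the best lower bounds on these {\em Ramsey numbers} came from random graphs. Mubayi and Verstra\"ete~\cite{MV} improved the exponent of $t$ for $F = C_5$ and $F = C_7$ by combining finite geometry with randomness. Their bounds were strengthened in~\cite{CMMV}, and Campos, Jenssen, Michelen, Pfender and Sahasrabudhe~\cite{CJMPS} improved on the random exponent for all longer odd cycles. For cliques, $r(K_s,t) = t^{s-1+o(1)}$ was proved by Mattheus and Verstra\"ete~\cite{MaV} for $s=4$ and by Brada\v{c}~\cite{B} for every fixed $s$.

None of this work improves the bounds for the four-cycle, which are
\begin{equation}\label{known}
c_1 \frac{t^{3/2}}{\log t} \le r(C_4,t) \le c_2 \frac{t^2}{\log^2 t}
\end{equation}
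for some constants $c_1,c_2>0$. The upper bound is due to Szemer\'edi (see~\cite{CLRZ}), and Erd\H{o}s conjectured that its exponent can be lowered (see~\cite{CG}). The exponent $3/2$ goes back to Spencer~\cite{S}, and the lower bound as stated was proved by Bohman and Keevash~\cite{BK} using the $C_4$-free process.

Pseudorandom graphs lead to the same exponent. It is shown in~\cite{MV} that an $F$-free $d$-regular graph on $n$ vertices, with nontrivial eigenvalues at most $\lambda$ in absolute value, gives $r(F,t) = \Omega(n\log^2 n/\lambda)$ for $t = \lceil 2n\log^2 n/d\rceil$. Polarity graphs then recover the lower bound in (\ref{known}). No other graph does better in this way, since a $C_4$-free graph has $d = O(\sqrt n)$ and $\lambda = \Omega(\sqrt d)$, and hence $n/\lambda = O((n/d)^{3/2})$. Our main result shows that $3/2$ is nevertheless not the right exponent.

\begin{thm}\label{main}
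There are $n$-vertex graphs of girth at least five with independence number at most $n^{7/11+o(1)}$. In particular, as $t \to \infty$,
\[
r(C_4,t) \ge t^{11/7-o(1)}.
\]
\end{thm}

As far as we know, $C_4$ is the first bipartite graph $F$ for which the exponent of $r(F,t)$ is shown to exceed the one given by random graphs. Erd\H{o}s's conjecture remains open.

Theorem~\ref{main} also bears on the problem of finding small graphs of given girth and large chromatic number~\cite{E}. For girth five and chromatic number $k$, at least $k^{2-o(1)}$ vertices are needed, and Spencer's theorem shows that $k^{3+o(1)}$ suffice.

\begin{cor}\label{chrom}
There are graphs of girth at least five and chromatic number at least $k$ on at most $k^{11/4+o(1)}$ vertices.
\end{cor}

This follows from Theorem~\ref{main} and the inequality $\chi(G) \ge |V(G)|/\alpha(G)$.

\medskip

Our construction starts from a triangle-free graph with nearly the smallest possible independence number, in which all four-cycles are confined to small blocks.

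\begin{thm}\label{grid}
For every $\delta>0$ there is $K$ such that the following holds for infinitely many prime powers $N$. There is a triangle-free graph $\Gamma$ on $\FF_N^2$ with $\alpha(\Gamma) \le N^{1+\delta}$, whose edges use at most $K$ directions, and in which every four-cycle lies on a line.
\end{thm}

To prove Theorem~\ref{main} we replace each vertex of $\Gamma$ by a large set of vertices. On each line we place a randomly labelled polarity graph, and keep those of its edges which lie over edges of $\Gamma$. Each polarity graph has large independent sets, but a large set is unlikely to be independent for all $K$ directions at once. The main danger is that two vertices over the same point of $\FF_N^2$ have common neighbors in two directions. We prevent this by making the $K$ labels of a vertex share two coordinates in a subfield, and giving each direction its own set of slopes in these coordinates. The remaining coordinates are independent, and this leaves enough randomness to bound the independence number.

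Several ingredients come from earlier work. Superimposing randomly labelled pseudorandom graphs is an idea of Alon and R\"odl~\cite{AR}, and random overlays are also used in~\cite{HHKP,CJMPS}. Random block constructions are used in~\cite{MV,MaV,CMMV}. The way we exclude parallelograms in Theorem~\ref{grid} is adapted from the rectangle-free subgraphs of the grid constructed by Conlon, Fox, He, Mubayi, Suk and Verstra\"ete~\cite{CFHMSV}. Lemma~\ref{matrix} uses the trace method of Ahlswede and Winter~\cite{AW}, and Lemma~\ref{fine} is a variant of the argument of Kleitman and Winston~\cite{KW}.

\section{Proof of Theorem \ref{grid}}

The following parameters are used throughout the paper. Fix $\varepsilon>0$ such that $1/\varepsilon \ge 10$ is an integer, and a power of two $K \ge 10^6/\varepsilon$. Let $1/\theta$ be a large power of two, and put
\[
q = \theta^{-1/\varepsilon} \qquad \text{and} \qquad N = q^3/K.
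\]
Asymptotic notation refers to $q\to\infty$ with $\varepsilon$ and $K$ fixed. Since $\theta = q^{-\varepsilon}$, every fixed power of $\log q$ is smaller than every fixed positive power of $1/\theta$. The elements of $[K]$ are called {\em colors}. We will use Spencer's theorem in the following form.

\begin{thm}[Spencer~\cite{S}]\label{spencer}
For every $m\ge2$ there is an $m$-vertex graph of girth at least five with independence number $O(m^{2/3}\log m)$.
\end{thm}

Because $K$ is large, a weak probability estimate for one color is enough for a union bound. We apply the next lemma three times.

\begin{lem}\label{amplify}
Suppose that for each $m \ge 1$ we are given at most $q^{11m}$ objects of size $m$. Suppose that each object of size $m$ is bad for color $i$ with probability at most $\theta^{m/200}$, independently over $i\in[K]$. Then with probability $1-o(1)$, every object is bad for at most $K/100$ colors.
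\end{lem}

\begin{proof}
The probability of failure is at most $\sum_{m\ge1} q^{11m}\,2^K\theta^{mK/20000} \le 2^K\sum_{m\ge1} q^{-39m} = o(1)$.
\end{proof}

We call the points of $\FF_N^2$ {\em cells}. Fix $K$ directions in $\FF_N^2$, one for each color. From now on a {\em line} is a line in one of these directions, and a line, or a pair of cells on it, has the color of its direction. The next lemma implies Theorem~\ref{grid}, since $q^3\theta^{-8} \le N^{1+3\varepsilon}$.

\begin{lem}\label{template}
There is a graph $\Gamma=\Gamma_1\cup\dots\cup\Gamma_K$ on the cells, where $\Gamma_i$ consists of pairs of color $i$, with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ is triangle-free, and every four-cycle of $\Gamma$ lies on a line.
\item[(b)] Let $X$ be a set of $m\ge q^3\theta^{-8}$ cells, and let $D = \lfloor\theta^3m/q^3\rfloor$. For all but at most $K/100$ colors $i$, every $X'\subseteq X$ with $|X'|\ge m/4$ spans a bipartite subgraph of $\Gamma_i$ with maximum degree at most $D$ and at least $Dm/32$ edges.
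\end{enumerate}
\end{lem}

\begin{proof}
We first build a graph $\Gamma'$ in which every cycle of length three or four lies on a line. Let $h=\log_2N$, and let $\Omega$ be the field of order $2^{\lceil\sqrt h\,\rceil}$. Give each line $\lambda$ two words $b(\lambda)\in\{0,1\}^h$ and $c(\lambda)\in\Omega^h$, so that distinct parallel lines have distinct $b$-words, and have $c$-words which agree in at most $\sqrt h$ positions. For the $c$-words, one may evaluate polynomials of degree less than $\lceil\sqrt h\,\rceil$ at $h$ fixed elements of $\Omega$. For each pair of distinct parallel lines $\mu,\mu'$, fix a position $k(\mu,\mu')$ in which $b(\mu)$ and $b(\mu')$ differ.

For each unordered pair of distinct lines $\mu,\mu'$, choose
\[
\tau(\mu,\mu')\in[K], \qquad \omega(\mu,\mu')\in\Omega, \qquad \beta(\mu,\mu')\in\{0,1\}^h
\]
uniformly and independently. Two cells $z,z'$ on a line $\lambda$ of color $i$ are adjacent in $\Gamma'$ if the following hold for all lines $\mu\ni z$ and $\mu'\ni z'$ other than $\lambda$:
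\begin{enumerate}
\item[(i)] $\tau(\mu,\mu')=i$;
\item[(ii)] if $\mu$ and $\mu'$ are parallel, then $c_k(\lambda)=\omega(\mu,\mu')$ for $k=k(\mu,\mu')$;
\item[(iii)] if $\mu$ and $\mu'$ are parallel, then $b_k(\lambda)=\beta_k(\mu,\mu')$ for every $k$ with $c_k(\mu)=c_k(\mu')$.
\end{enumerate}

Suppose that two cells on a line $\mu$ have a common neighbor $z\notin\mu$, and let $\mu'$ be the line through $z$ parallel to $\mu$. By (i), both edges have color $\tau(\mu,\mu')$. So they lie on the same line through $z$, and this line meets $\mu$ twice, which is impossible. Hence every triangle lies on a line, and so does every four-cycle with two consecutive edges of the same color.

Consider a four-cycle in which consecutive edges have different colors. If two opposite edges lie on the lines $\mu$ and $\mu'$, then the other two both have color $\tau(\mu,\mu')$. So the cycle is a parallelogram, with sides on parallel lines $\lambda,\lambda'$ and parallel lines $\mu,\mu'$. Let $k=k(\mu,\mu')$. Applying (ii) to the edges on $\lambda$ and $\lambda'$ gives $c_k(\lambda)=c_k(\lambda')$. Applying (iii) to the edges on $\mu$ and $\mu'$ then gives $b_k(\mu)=\beta_k(\lambda,\lambda')=b_k(\mu')$, contradicting the choice of $k$. Thus all cycles of length three or four in $\Gamma'$ lie on lines.

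For a fixed line $\lambda$, the pair $\{\mu,\mu'\}$ in (i)--(iii) determines $\{z,z'\}$. So the pairs of cells on $\lambda$ are edges independently, each with probability at least
\[
K^{-K^2}\bigl(|\Omega|\,2^{\sqrt h}\bigr)^{-K} = q^{-o(1)} \ge \theta^{1/2}.
\]
By the Chernoff bound, two given disjoint sets of $a$ cells on $\lambda$ are joined by fewer than $\theta a^2$ edges with probability at most $\exp(-\theta^{1/2}a^2/8)$. There are at most $KN^{2a+1}$ choices for the line and the two sets. We may therefore fix $\Gamma'$ so that
\begin{equation}\label{dense}
\text{any two disjoint sets of $a\ge1/\theta$ cells on one line are joined by at least $\theta a^2$ edges.}
\end{equation}

It remains to remove the triangles. By Theorem~\ref{spencer}, there is a triangle-free graph $\Lambda$ on $1/\theta$ vertices with $\alpha(\Lambda)\le\theta^{-3/4}$. Choose $\phi_i(z)\in V(\Lambda)$ uniformly and independently for all colors $i$ and cells $z$. Let $\Gamma_i$ consist of the edges $zz'$ of $\Gamma'$ of color $i$ for which $\phi_i(z)\phi_i(z')\in E(\Lambda)$. Then (a) holds.

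Suppose that color $i$ fails (b) for sets $X'\subseteq X$. Take a maximal subgraph $H$ of $\Gamma_i[X']$ with maximum degree at most $D$, and let $Y$ be the set of cells of $X'$ whose degree in $H$ is less than $D$. By maximality, $\Gamma_i[Y]$ has maximum degree less than $D$. Also $|Y|>m/8$, since otherwise $H$ has at least $Dm/16$ edges, and at least half of them form a bipartite graph.

For each line $\lambda$ of color $i$, let $I_\lambda$ be the set of values which $\phi_i$ takes at least $D/\theta$ times on $Y\cap\lambda$. By (\ref{dense}) with $a=D/\theta$, the set $I_\lambda$ is independent in $\Lambda$. The other values account for at most $ND/\theta^2\le\theta m$ cells of $Y$ in total. So at least $m/10$ cells $z\in X$ satisfy $\phi_i(z)\in I_\lambda$, where $\lambda$ is the line of color $i$ through $z$. There are at most $2^{N/\theta}\le2^m$ choices for the sets $I_\lambda$, and at most $2^m$ choices for these cells. Hence color $i$ fails for $X$ with probability at most $4^m\theta^{m/40}\le\theta^{m/200}$, and (b) follows from Lemma~\ref{amplify}.
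\end{proof}

\section{The random block construction}

Let $\FF=\FF_{q^4}$. For points of $\FF^2$, write $(a,b)\sim(a',b')$ if $b+b'=aa'$. This is the affine part of a polarity graph, with loops allowed, and it is $q^4$-regular. Two distinct points have exactly one common neighbor if their first coordinates differ, and none otherwise.

Let $A$ be the adjacency matrix of this graph, and let $\tilde A$ be obtained by subtracting $q^{-4}$ from every entry of $A$. Then $\tilde A^2=q^4I-E$, where $E$ is the positive semidefinite $0/1$ matrix which records equality of first coordinates. So in the positive semidefinite order,
\begin{equation}\label{spectral}
\tilde A^2\preceq q^4I.
\end{equation}

Fix a nonzero $\FF_q$-linear map $L:\FF\to\FF_q$ with $L(1)=0$, and a partition of $\FF_q$ into sets $\Sigma_1,\dots,\Sigma_K$ of equal size. The map $L$ is constant on the cosets of $\FF_q$ in $\FF$, and for each $i$ it takes a value in $\Sigma_i$ on exactly $N$ of them.

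\medskip

{\bf Vertices.} The vertex set is $\FF_N^2\times\FF_q\times\FF_q\times[q^3]$, of size
\[
n=q^{11}/K^2.
\]
The $q^3$ vertices with first three coordinates $(z,u,w)$ form the {\em class} $(z,u,w)$, and we say that they lie in the cell $z$.

\medskip

{\bf Coarse labels.} For each color $i$ and cell $z$ we choose $x_i(z)\in\FF$ with $L(x_i(z))\in\Sigma_i$, and $y_i(z)\in\FF_q$. We require that the $N$ cosets $x_i(z)+\FF_q$ along each line of color $i$ are distinct. For a class $C=(z,u,w)$ and a cell $z$, define
\[
P_i(C)=\{x_i(z)+u\}\times L^{-1}(y_i(z)+w) \qquad\text{and}\qquad P_i(z)=(x_i(z)+\FF_q)\times\FF.
\]
The sets $P_i(C)$ have size $q^3$, and they partition $P_i(z)$ as $C$ runs over the classes in $z$. For $v\in C$ we also write $P_i(v)=P_i(C)$.

\medskip

{\bf Fine labels.} For each color $i$ we choose a map $\pi_i$ from the vertices to $\FF^2$ which sends each class $C$ bijectively onto $P_i(C)$. Note that $\pi_i$ is injective on the vertices whose cells lie on any one line of color $i$.

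\medskip

{\bf Edges.} Take the graph on $2q^3$ vertices from Theorem~\ref{spencer}. It has $O(q^{9/2})$ edges, since it is $C_4$-free. Deleting the $q^3$ vertices of largest degree leaves a graph $J$ on $q^3$ vertices with girth at least five, maximum degree $O(q^{3/2})$ and $\alpha(J)\le q^2/\theta$.

Define a graph $G_0$ as follows. Place a copy of $J$ on each class, and call these edges {\em inner}. Join a vertex $v$ in cell $z$ to a vertex $v'$ in cell $z'$ by an {\em outer edge of color $i$} if
\[
zz'\in\Gamma_i \qquad\text{and}\qquad \pi_i(v)\sim\pi_i(v').
\]

\begin{lem}\label{cycles}
For every choice of labels, $G_0$ is triangle-free, and every four-cycle of $G_0$ alternates between inner and outer edges.
\end{lem}

\begin{proof}
Let $v$ and $v'$ be distinct vertices in the same cell, in classes $(z,u,w)$ and $(z,u',w')$. Suppose that both are joined to a vertex $v''$ by outer edges. These edges lie over the same edge of $\Gamma$, so they have the same color $i$. Write $\pi_i(v)=(x_i(z)+u,b)$ and $\pi_i(v')=(x_i(z)+u',b')$, and let $a$ be the first coordinate of $\pi_i(v'')$. Then $b-b'=a(u-u')$. Since $\pi_i(v)\ne\pi_i(v')$, we have $u\ne u'$, and applying $L$ gives
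\begin{equation}\label{slope}
\frac{w-w'}{u-u'}=L(a)\in\Sigma_i.
\end{equation}
So $v$ and $v'$ lie in different classes, and they determine the color $i$.

Now take a cycle of length three or four. It has an outer edge, as $J$ has girth at least five. Its outer edges project to a closed walk in $\Gamma$, so by Lemma~\ref{template}(a) there are two or four of them. If there are two, then they are not consecutive, since two vertices of one class have no common outer neighbor. In this case the cycle is an alternating four-cycle.

Suppose that there are four outer edges. If the four cells are distinct, then they lie on a line by Lemma~\ref{template}(a). Otherwise two opposite vertices share a cell, so by (\ref{slope}) all four edges have the same color, and again the cells lie on a line. If this line has color $i$, then $\pi_i$ maps the cycle injectively to a four-cycle in $(\FF^2,\sim)$, which does not exist.
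\end{proof}

\section{Choosing the coarse labels}

We need a matrix Chernoff bound with a very small failure probability. This is available if we may discard some of the summands. All matrix norms are operator norms.

\begin{lem}\label{matrix}
Let $d\ge3$, $D\ge1$ and $\rho,R,k>0$. Let $\Pi_1,\dots,\Pi_m$ be diagonal $d\times d$ matrices with entries in $\{0,1\}$ and $\sum_j\Pi_j\preceq DI$. Let $B_1,\dots,B_m$ be independent random positive semidefinite matrices with $\|B_j\|\le R$ and $\EE B_j\preceq\rho\Pi_j$. Then with probability at least $1-2^m\theta^k$, there is a set $S\subseteq[m]$ omitting at most $k$ indices such that
\[
\Bigl\|\sum_{j\in S}B_j\Bigr\|\le21\,(R+\rho D/\theta)\log d.
\]
\end{lem}

\begin{proof}
Put $\mu=\rho/\theta$, $\eta=1/(18(R+\mu))$ and $Y_j=\eta(B_j-3\mu\Pi_j)$. Then $\|Y_j\|\le1$ and
\[
Y_j^2\preceq2\eta^2(B_j^2+9\mu^2\Pi_j)\preceq\eta(B_j+\mu\Pi_j).
\]
Consequently,
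\begin{equation}\label{exp}
e^{Y_j}\preceq I+Y_j+Y_j^2\preceq I+2\eta(B_j-\mu\Pi_j).
\end{equation}

Start with $Z=0$ and examine $j=1,\dots,m$ in turn. If $\tr(e^ZB_j)\le\mu\tr(e^Z\Pi_j)$, put $j$ in $S$ and add $Y_j$ to $Z$. Otherwise discard $j$. By Markov's inequality, each index is discarded with conditional probability at most $\theta$. So more than $k$ indices are discarded with probability at most $2^m\theta^k$.

When $j$ is put in $S$, the Golden--Thompson inequality $\tr e^{Z+Y}\le\tr(e^Ze^Y)$ for symmetric matrices~\cite{Bh} and (\ref{exp}) show that $\tr e^Z$ does not increase. At the end we have $\tr e^Z\le d$, and hence $Z\preceq(\log d)I$. This gives $\|\sum_{j\in S}B_j\|\le\eta^{-1}\log d+3\mu D$, which implies the stated bound.
\end{proof}

A {\em transversal of width $1$} is a set of classes lying in distinct cells, and a {\em transversal of width $q$} is a set of cells. The members of a transversal are called {\em pieces}. If $C$ is a piece of a transversal of width $s$, then $P_i(C)$ is a coset of $\{0\}\times\ker L$ or of $\FF_q\times\FF$. In both cases it has $s^2q^3$ elements, and each point of $\FF^2$ has at most $s$ neighbors in it.

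Given functions $f_C,g_C:P_i(C)\to[0,1]$ for the pieces $C$ in some set $\cR'$, let
\[
e_i(f,g)=\sum_{(C,C')}\ \sum_{p\sim p'}f_C(p)\,g_{C'}(p').
\]
Here the first sum is over ordered pairs of pieces in $\cR'$ whose cells are adjacent in $\Gamma_i$, and the second is over $p\in P_i(C)$ and $p'\in P_i(C')$.

Let $\cR$ be a transversal of size $m$ and width $s$. We say that color $i$ {\em mixes} $\cR$ if
\begin{equation}\label{mix}
e_i(f,g)\ge\theta^4(m\sigma)^2/q^7
\end{equation}
whenever $\cR'\subseteq\cR$ has at least $m/4$ pieces, the number $\sigma$ satisfies $m\sigma\ge sq^7\theta^{-8}$, and all the functions $f_C,g_C$ with $C\in\cR'$ have sum at least $\sigma$. Put
\[
m_0=q^4\theta^{-9}.
\]

\begin{lem}\label{coarse}
The coarse labels can be chosen so that every transversal of size at most $m_0$ is mixed by all but at most $K/50$ colors.
\end{lem}

\begin{proof}
Choose the coarse labels uniformly among all allowed choices. They are then independent for different colors. Fix a transversal $\cR$ of size $m\le m_0$ and width $s$. We may assume $m\ge q^3\theta^{-8}$, since otherwise no $\sigma\le s^2q^3$ is admissible and there is nothing to prove.

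Apply Lemma~\ref{template}(b) to the cells of $\cR$, and let $i$ be a color which is not among the exceptions. By Lemma~\ref{amplify}, it suffices to show that $i$ fails to mix $\cR$ with probability at most $\theta^{m/200}$.

Fix $\cR'\subseteq\cR$ with $|\cR'|\ge m/4$. Lemma~\ref{template}(b) gives a bipartite graph $H$ on $\cR'$, with parts $S$ and $T$, which does not depend on the labels. It has at least $Dm/32$ edges and maximum degree at most $D=\lfloor\theta^3m/q^3\rfloor\le q\theta^{-6}$. Put $\rho=s^2/q$, so that $\rho D/\theta\le s^2\theta^{-7}$.

Let $W$ be the block matrix whose block $W_{CC'}$, for $C\in T$ and $C'\in S$, is the submatrix $\tilde A[P_i(C),P_i(C')]$ if $CC'\in H$, and is zero otherwise. Each block has norm at most $s+s^2/q\le2s$. Let $\mathcal E$ be the event that there are $S'\subseteq S$ and $T'\subseteq T$, each omitting at most $m/128$ pieces, such that
\begin{equation}\label{norm}
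\|W[T',S']\|\le s\theta^{-4}.
\end{equation}

We first show that $\mathcal E$ implies (\ref{mix}) for $\cR'$. Scale the functions down so that each has sum exactly $\sigma$. Then $\|f\|_2^2,\|g\|_2^2\le m\sigma$. At least $Dm/64$ edges of $H$ join $T'$ to $S'$, so
\[
e_i(f,g)\ge\frac{Dm}{64}\cdot\frac{\sigma^2}{q^4}-s\theta^{-4}m\sigma\ge\Bigl(\frac{\theta^3}{128}-\theta^4\Bigr)\frac{(m\sigma)^2}{q^7}\ge\theta^4\frac{(m\sigma)^2}{q^7}.
\]

To estimate the probability of $\mathcal E$, we pass to the model in which the pairs $(x_i(z),y_i(z))$, for the $m$ cells $z$ of $\cR$, are independent and uniform in $\FF\times\FF_q$. Since $N(N-1)\cdots(N-k+1)\ge(N/e)^k$ for $k\le N$, each outcome is at most $(eK)^m$ times as likely in the original model as in this one. We need only count outcomes in which pieces on a common line of color $i$ have disjoint sets $P_i(C)$. In the new model the sets $P_i(C)$ are independent, and each contains any given point with probability $s^2q^3/q^8=\rho/q^4$. We apply Lemma~\ref{matrix} twice, with $k=m/128$ and $d\le n$.

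First condition on the labels of $T$. For $C'\in S$, let $B_{C'}$ be the block diagonal matrix with blocks $W_{CC'}W_{CC'}^{\mathsf T}$ for $C\in T$. Its norm is at most $4s^2$. If $CC'\in H$, then by (\ref{spectral}),
\[
\EE\,W_{CC'}W_{CC'}^{\mathsf T}=\frac{\rho}{q^4}\,\tilde A^2[P_i(C),P_i(C)]\preceq\rho I.
\]
So Lemma~\ref{matrix} applies, with $\Pi_{C'}$ the projection onto the blocks of the neighbors of $C'$ in $H$. Except with probability $2^m\theta^{m/128}$, it gives a set $S'\subseteq S$ omitting at most $m/128$ pieces such that for every $C\in T$,
\begin{equation}\label{rows}
\|W[C,S']\|^2=\Bigl\|\sum_{C'\in S'}W_{CC'}W_{CC'}^{\mathsf T}\Bigr\|\le21(4s^2+s^2\theta^{-7})\log n\le R,
\end{equation}
where $R=s^2\theta^{-15/2}$.

Next condition instead on the labels of $S$, with the sets $P_i(C')$ disjoint along each line of color $i$, and fix an arbitrary $S'\subseteq S$. For $C\in T$, let $B_C=W[C,S']^{\mathsf T}W[C,S']$ if this matrix has norm at most $R$, and let $B_C=0$ otherwise. The neighbors of $C$ in $S'$ lie on one line, so their sets $P_i(C')$ are disjoint. If $Q$ is the union of these sets, then the expectation of $W[C,S']^{\mathsf T}W[C,S']$ is $(\rho/q^4)\tilde A^2[Q,Q]$, padded with zeros. Thus $\EE B_C\preceq\rho\Pi_C$, where $\Pi_C$ projects onto the blocks of the neighbors of $C$. Except with probability $2^m\theta^{m/128}$, Lemma~\ref{matrix} gives a set $T'\subseteq T$ omitting at most $m/128$ pieces such that
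\begin{equation}\label{all}
\Bigl\|\sum_{C\in T'}B_C\Bigr\|\le21(R+s^2\theta^{-7})\log n\le s^2\theta^{-8}.
\end{equation}

Take a union bound over the at most $2^m$ choices of $S'$ in the second application. For the set $S'$ in (\ref{rows}) no matrix $B_C$ is replaced by zero, so (\ref{all}) gives (\ref{norm}). Returning to the original model and summing over $\cR'$, the probability that $i$ fails to mix $\cR$ is at most
\[
2^m(eK)^m(2^m+4^m)\,\theta^{m/128}\le\theta^{m/200}. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix coarse labels as in Lemma~\ref{coarse}. Call a set $I$ of vertices {\em regular} if, for some $m$, $k$ and $b$, it meets exactly $m$ cells, it meets exactly $k$ classes in each of these cells, it has exactly $b$ vertices in each of these classes, and
\[
b\le q^2/\theta \qquad\text{and}\qquad |I|=mkb\ge q^7\theta^{-11}.
\]

Suppose that $U\subseteq I$, and that sets $X_v,Y_v\subseteq P_i(v)$ are given for $v\in U$. Let $e_i(U)$ be the number of quadruples $(v,p,v',p')$ such that $v,v'\in U$ lie in cells adjacent in $\Gamma_i$, $p\in X_v$, $p'\in Y_{v'}$ and $p\sim p'$. We say that color $i$ is {\em rich} for $I$ if
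\begin{equation}\label{rich}
e_i(U)\ge\theta^7|I|^2/q
\end{equation}
whenever $|U|\ge|I|/2$ and all the sets $X_v,Y_v$ have size at least $\theta q^3$. This property does not depend on the fine labels.

\begin{lem}\label{manyrich}
Every regular set $I$ has at least $K/2$ rich colors.
\end{lem}

\begin{proof}
Suppose first that $m\le m_0$, and let $\cR$ be the transversal of width $q$ formed by the cells which meet $I$. We claim that every color $i$ which mixes $\cR$ is rich for $I$.

Let $U$, $X_v$ and $Y_v$ be as in the definition. At least $m/3$ cells $z\in\cR$ contain at least $kb/4$ vertices of $U$. For these cells put
\[
f_z=\frac1b\sum_v\mathbf 1_{X_v} \qquad\text{and}\qquad g_z=\frac1b\sum_v\mathbf 1_{Y_v},
\]
where $v$ runs over the vertices of $U$ in $z$. These functions take values in $[0,1]$ and have sum at least $\sigma=\theta q^3k/4$. Moreover $m\sigma=\theta q^3|I|/(4b)\ge q^8\theta^{-8}$. By (\ref{mix}),
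\[
e_i(U)\ge b^2e_i(f,g)\ge\frac{\theta^4(bm\sigma)^2}{q^7}=\frac{\theta^6|I|^2}{16q},
\]
which proves the claim. The lemma follows in this case from Lemma~\ref{coarse}.

Now suppose that $m>m_0$. Choose $m_0$ of the $m$ cells uniformly at random, and then a uniformly random vertex of $I$ in each of them. Let $R$ be the resulting set of vertices, and let $\cR$ be the transversal of width $1$ formed by their classes. Each vertex of $I$ lies in $R$ with probability $m_0/|I|$, and each pair with probability at most $(m_0/|I|)^2$.

Let $i$ be a color which is not rich for $I$, and fix $U$, $X_v$ and $Y_v$ violating (\ref{rich}). Since $\EE|R\cap U|\ge m_0/2$, we have $|R\cap U|\ge m_0/4$ with probability at least $1/3$. Since $\EE\,e_i(R\cap U)\le\theta^7m_0^2/q$, we have $e_i(R\cap U)<\theta^6m_0^2/q$ with probability at least $1-\theta$. If both events occur, then the indicator functions of $X_v$ and $Y_v$ for $v\in R\cap U$ violate (\ref{mix}) with $\sigma=\theta q^3$. This value of $\sigma$ is admissible, as $m_0\sigma=q^7\theta^{-8}$.

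So each color which is not rich fails to mix $\cR$ with probability at least $1/4$. By Lemma~\ref{coarse}, there are at most $4K/50<K/2$ such colors.
\end{proof}

Now choose the fine labels uniformly at random, independently for all colors and classes.

\begin{lem}\label{fine}
If color $i$ is rich for a regular set $I$, then the probability that $I$ spans no outer edge of color $i$ is at most $\theta^{|I|/200}$.
\end{lem}

\begin{proof}
As in the proof of Lemma~\ref{coarse}, at the cost of a factor $e^{|I|}$ we may assume that the points $\pi_i(v)\in P_i(v)$ for $v\in I$ are independent and uniform. We reveal them one at a time, for as long as the set $U$ of unrevealed vertices has size at least $|I|/2$.

At each step, for $v\in U$, let $Y_v$ be the set of values of $\pi_i(v)$ which would create no edge of color $i$ between $v$ and a revealed vertex. There are two kinds of step.
\begin{enumerate}
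\item[(1)] If some $v\in U$ has $|Y_v|<\theta q^3$, reveal $\pi_i(v)$ for one such $v$. Call the step {\em lucky} if $\pi_i(v)\in Y_v$.
\item[(2)] Otherwise, for $v\in U$ and $p\in P_i(v)$, let $d(v,p)$ be the number of pairs $(v',p')$ with $v'\in U$, $p'\in Y_{v'}$ and $p\sim p'$ for which the cells of $v$ and $v'$ are adjacent in $\Gamma_i$. Put
\[
X_v=\{p\in P_i(v):d(v,p)<\theta^7|I|/q^4\}.
\]
Then $e_i(U)=\sum_{v\in U}\sum_{p\in X_v}d(v,p)<\theta^7|I|^2/q$. Since $i$ is rich, some $v\in U$ has $|X_v|<\theta q^3$. Reveal $\pi_i(v)$ for one such $v$, and call the step {\em lucky} if $\pi_i(v)\in X_v$.
\end{enumerate}

Each step is lucky with conditional probability less than $\theta$. The sum $\sum_{v\in U}|Y_v|$ starts at $|I|q^3$ and never increases, and an unlucky step of the second kind decreases it by at least $\theta^7|I|/q^4$. So there are at most $q^7\theta^{-7}\le|I|/4$ such steps.

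If $I$ spans no edge of color $i$, then every step of the first kind is lucky. Since there are at least $|I|/2$ steps, at least $|I|/4$ of them are lucky. The required probability is therefore at most $(2e)^{|I|}\theta^{|I|/4}\le\theta^{|I|/200}$.
\end{proof}

\medskip

{\bf Proof of Theorem \ref{main}.} Call a regular set $I$ bad for color $i$ if $i$ is rich for $I$ and $I$ spans no outer edge of color $i$. By Lemmas~\ref{amplify} and~\ref{fine}, with probability $1-o(1)$ every regular set is bad for at most $K/100$ colors. By Lemma~\ref{manyrich}, every regular set then spans an edge of $G_0$.

Let $I$ be an independent set of $G_0$. It has at most $\alpha(J)\le q^2/\theta$ vertices in each class. Round its size in each class that it meets down to a power of two, and keep only the classes with the value which accounts for the most vertices. Then do the same with the number of classes in each cell. This leaves $\Omega(|I|/\log^2n)$ vertices, and they form a regular set if $|I|\ge q^7\theta^{-12}$. Hence with probability $1-o(1)$,
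\begin{equation}\label{alpha}
\alpha(G_0)\le q^7\theta^{-12}.
\end{equation}

It remains to remove the alternating four-cycles. Say that two outer edges {\em conflict} if they lie in a common four-cycle. The outer edges between two given classes are either absent or form a uniformly random perfect matching, and the coarse labels determine which case occurs. By Lemma~\ref{cycles}, the edges which conflict with an outer edge $vv'$ are the outer edges between the inner neighborhoods of $v$ and $v'$. These neighborhoods have size at most $\Delta=O(q^{3/2})$. For $k=\lceil\log n\rceil$, they are joined by at least $k$ edges with probability at most
\[
\binom{\Delta}{k}\Bigl(\frac{\Delta}{q^3}\Bigr)^k\le\Bigl(\frac{O(1)}{k}\Bigr)^k\le n^{-3}.
\]
So we may fix the fine labels so that (\ref{alpha}) holds and every outer edge has at most $\log n$ conflicts.

Order the outer edges uniformly at random. Let $G$ consist of all inner edges, together with each outer edge which precedes all the edges it conflicts with. By Lemma~\ref{cycles}, $G$ has girth at least five.

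Let $t=q^7\theta^{-13}$, and consider a set of $t$ vertices which spans no inner edge. By (\ref{alpha}) and Tur\'an's theorem, it spans at least $t/(3\theta)$ outer edges of $G_0$. Among them we can greedily choose $\Omega(t/(\theta\log^2n))$ edges whose closed neighborhoods in the conflict graph are pairwise disjoint. These edges belong to $G$ independently, each with probability at least $1/(1+\log n)$. The set is therefore independent in $G$ with probability at most
\[
\exp\bigl(-\Omega(t/(\theta\log^3n))\bigr)\le n^{-2t}.
\]
By a union bound, some choice of $G$ has $\alpha(G)<t=q^{7+13\varepsilon}$.

The graph $G$ has $q^{11}/K^2$ vertices, and consecutive permitted values of $q$ differ by the constant factor $2^{1/\varepsilon}$. Passing to induced subgraphs gives, for every $n$, an $n$-vertex graph of girth at least five with independence number $O(n^{(7+13\varepsilon)/11})$. Since $\varepsilon$ can be arbitrarily small, the theorem follows. \qed

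\section{Concluding remarks}

$\bullet$ The construction can be carried out over $\FF_{q^j}$ for any $j\ge2$, with classes of size $q^{j-1}$ and $N=q^{j-1}/K$. It then has about $q^{3j-1}$ vertices and degree at most about $q^j$, so the best exponent it could give is $(3j-1)/(2j-1)$. Our restriction to $j=4$ comes from the first case of Lemma~\ref{manyrich}, where we need $J$ to have independence ratio about $1/q$. It would be interesting to know whether $j=3$ and $j=2$ give the exponents $8/5$ and $5/3$.

\medskip

$\bullet$ A disproof of Erd\H{o}s's conjecture would require $C_4$-free graphs of degree $n^{1/2-o(1)}$. In a construction like ours, the coordinates shared by the $K$ labels of a vertex would then make up almost all of each label, and too little randomness would remain for our union bounds.

\medskip

$\bullet$ For a cycle of length $\ell$, random graphs give $r(C_\ell,t)\ge t^{(\ell-1)/(\ell-2)-o(1)}$. This exponent is now known not to be optimal for $\ell=4$ and for all odd $\ell\ge5$. We expect the same for even $\ell\ge6$. Our argument does not apply directly, because the slopes in (\ref{slope}) only distinguish paths of length two.

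\end{document}
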